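# Maximal intersecting families of linear size

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $m(r)$ be the least size of an intersecting family of $r$-sets to which no further $r$-set can be added. We prove that $m(r)=O(r)$. This determines the order of magnitude in a problem of Meyer and of Erdős and Lovász. The previous upper bounds were quadratic for special values of $r$, and $r^5$ in general.

## 1. Introduction

All sets are taken from an infinite ground set. A *cover* of a family is a set meeting all its members. An intersecting $r$-uniform family is *maximal* if all its $r$-element covers belong to it. Meyer [10] and Erdős and Lovász [5] asked for the least size $m(r)$ of such a family.

**Previous results.** A projective plane of order $r-1$ gives $m(r)\le r^2-r+1$, and Füredi [8] showed that this bound can be beaten. The best upper bounds known to us are:

- $m(r)\le r^2/2+O(r)$ when $r-1$ is a prime power (Boros, Füredi and Kahn [3]);
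- $m(r)\le r^5$ for all $r$ (Blokhuis [1]).

Dow, Drake, Füredi and Larson [4] proved $m(r)\ge 3r$ for $r\ge4$. Sivashankar [12] recently improved this to $((41-\sqrt{19})/12-o(1))r$.

Kahn [9] constructed intersecting $r$-uniform families with $O(r)$ members and no cover of size less than $r$. This property is weaker than maximality, and his work left open whether $m(r)$ is linear. We show that it is.

**Theorem 1.** *There is an absolute constant $C_0$ such that, for every $r$, some intersecting $r$-uniform family has at most $C_0r$ covers of size at most $r$. Consequently $m(r)\le C_0r$, and so $m(r)=\Theta(r)$.*

The consequence holds because every member of a maximal extension of a family is a cover of that family. Our constant is very large.

**Method.** Bohman, Cooper, Frieze, Martin and Ruszinkó [2] analysed the random greedy intersecting process by showing that a linear-size seed can decide its outcome. By a first-moment argument, $3r$ random edges through a point destroy every $r$-element cover avoiding that point. Their seed forces the final family to be as large as possible. We use the same principle to force it to be as small as possible, up to a constant factor.

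We also borrow from Kahn [9] the use of expanders to exclude covers that mix different parts of a construction. Recovering a finite set from its projections is classical (see [11]). The cyclic arrangement in Section 4 was suggested by the construction of Frankl, Ota and Tokushige [6].

The proof passes through a family that is not quite intersecting. Families may have repeated members. The *disjointness graph* $G$ of a family $F$ joins disjoint members, and $N(g)$ denotes the neighbourhood of $g$ in $G$.

**Definition.** A nonempty $k$-uniform family $F$ is *$C$-locking* if:

- **(L1)** $|F|\le Ck$, and every point lies in at most $C$ members;
- **(L2)** $G$ is triangle-free, with all degrees between $1$ and $C$;
- **(L3)** for every $g\in F$, the only cover of $F\setminus N(g)$ of size at most $k$ is $g$.

**Proposition A.** *There is an integer $C\ge2$ such that $C$-locking $k$-uniform families exist for all $k$ in an infinite arithmetic progression.*

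**Proposition B.** *For each integer $C\ge 2$ there is $h_0$ with the following property. Let $h\ge h_0$, let $k$ be large in terms of $C$ and $h$, and suppose that a $C$-locking $k$-uniform family exists. Then some intersecting $(k+h)$-uniform family has $O_{C,h}(k)$ covers of size at most $k+h$.*

These imply Theorem 1. Every large $r$ equals $k+h$ with $k$ in the progression and $h\ge h_0$ bounded. For the finitely many remaining $r$, take all $r$-subsets of a $(2r-1)$-set.

Sections 2 and 3 prove Proposition A. Section 4 proves Proposition B and is independent of them.

## 2. Two families that determine each other

**Lemma 2.** *There are positive integers $Q,z,d_A,d_B$ and $M=256d_A=310d_B$ such that, for every large $q\equiv1\pmod Q$, there are families $\mathcal A,\mathcal B$ on a set $X$ with the following properties.*

*(a) Each family has $Mq$ members. Members of $\mathcal A$ have size $a=310(q-z)$, and members of $\mathcal B$ have size $b=256(q-z)$. Each point of $X$ lies in exactly $d_A$ members of $\mathcal A$ and $d_B$ members of $\mathcal B$.*

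*(b) $|\alpha\cap\beta|\le1$ for all $\alpha\in\mathcal A$ and $\beta\in\mathcal B$.*

*(c) $\mathcal A$ is intersecting.*

*(d) Each member $\gamma$ of either family is the only set of size at most $|\gamma|$ that meets all those members of the other family which $\gamma$ meets.*

### 2.1 Construction

Put
$$n=256^2,\quad J=(n+4)!,\quad R=10nJ,\quad t=1200n,\quad z=2Rt+1,\quad Q=(39Rt)!.$$
Every positive integer up to $39Rt$ is a unit modulo $q$. For nonzero $x\in\mathbb Z_q$, let $\operatorname{sgn}x$ be $1$ if $x$ has a representative in $(0,q/2)$, and $-1$ otherwise. Write $\|x\|$ for the least absolute value of a representative. Let $\Sigma=\{-2,-1,0,1,2\}$.

We use disjoint *zones*, each consisting of several *layers*. A layer is a copy of $\mathbb Z_q\times\{0,\dots,q-1\}$, and its point $(x,d)$ has *level* $d$. An *arm* is a line $x=x_0+\sigma d$ in a zone, together with a choice of layer at each level. Level $0$ will be deleted, so the choice there is immaterial.

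There are $n$ *$A$-types* $i\in[n]$, which we also identify with the points of the affine plane of order $256$. A type $i$ and a parameter $v\in\mathbb Z_q$ determine $310$ arms, as follows.

**Plain zones.** There are $257$ of these, one for each direction of the affine plane. The layers correspond to the $256$ affine lines in that direction. The arm is $x=v+(i+2)d$, always in the layer whose affine line contains $i$.

**The patch zone.** This zone has $256$ layers, and the arm is $x=v-10Ri^2+(i+2)d$. Its *cuts* are the real numbers $0$, $q$ and
$$\ell q/t+10Rs+5R\qquad(0\le\ell<t,\ 0\le s<2n).$$
Between each two consecutive cuts, fix a distribution of the types with $256$ in each layer. Between the cuts $\ell q/t+10Rs\pm5R$, where $1\le s<2n$, choose it so that any two types with sum $s$ share a layer. This is possible because these pairs form a matching.

**Hook zones.** There are $26$ of these, one for each multiplier
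$$\mu\in\{m,\ 3Rtm:1\le m\le13\}.$$
The layers are the pairs $(y,e)\in\{\pm1\}^\Sigma\times[16]$. Give each type a triple $(j,\omega,e)\in\{3,4\}\times\{\pm1\}^\Sigma\times[16]$, using each triple $64$ times. The type has two arms, indexed by $\iota=\pm1$. Arm $\iota$ is the line $x=\mu v+\iota jd$. At level $d\ne0$ it lies in the layer $(y,e)$ given by
$$y_\sigma=\iota\,\omega_\sigma\operatorname{sgn}((\iota j-\sigma)d)\qquad(\sigma\in\Sigma).\tag{1}$$
For $0<d<q/12$, both arms lie in layer $(\omega,e)$.

A *$B$-type* consists of a zone, a slope $\sigma\in\Sigma$ and, for a hook zone, a sign $\delta$. With parameter $u\in\mathbb Z_q$, it occupies the line $x=u+\sigma d$ in $256$ layers. These are all the layers of a plain or patch zone, or the layers with $y_\sigma=\delta$ of a hook zone. There are $1550$ such types.

**Deleting levels.** In plain and hook zones the cuts are $\ell q/t$ for $0\le\ell\le t$. In these zones, delete the $z$ levels within distance $R$ of a cut. In the patch zone, delete the levels within distance $J$ of a cut. There are at most $(2nt+2)(2J+1)\le z$ of them. Then delete the highest remaining levels of the patch zone until exactly $z$ are gone. Let $X$ be the set of surviving points.

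A *slab* is the interval of surviving levels between consecutive cuts. A *box* is the part of one layer in one slab. A *segment* is the part of a line in one box. Every arm stays in one layer between consecutive cuts. For hooks this holds because the signs in (1) change only at multiples of $q/120$.

**Members.** Each type and parameter now give a union of segments, called a *base member*. Put the base members in $\mathcal A$ or $\mathcal B$ according to their type. Also include every set obtained from a base member by translating exactly one of its segments by $J$ in the $x$-coordinate. Finally, repeat base members so that each $A$-type has $V_A$ members per parameter and each $B$-type has $V_B$, where $V_A,V_B$ are constants with $nV_A=1550V_B$.

Every nonzero difference of slopes within a zone divides $J$. Hence:

> $(*)$ Translating one or both of two nonparallel lines by $J$ changes their crossing level by at most $J$, modulo $q$.

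### 2.2 Proof of (a), (b) and (c)

**(a)** The two arms of a hook cross only at level $0$. By $(*)$, the segments of every member are therefore disjoint, which gives the stated sizes.

Each box is visited by exactly $256$ pairs ($A$-type, arm). In a hook zone this is because, for fixed $j,\iota,d$, the map $\omega\mapsto y$ in (1) is a bijection. Each box is also visited by exactly five $B$-types. As the parameter varies, a segment runs through all its translates, and these partition its box. So $d_A=256V_A$ and $d_B=5V_B$.

We also note that every box contains $A$-segments of at least three slopes and $B$-segments of five slopes.

**(b)** First ignore translations and deletions. We claim that there is at most one pair (arm of $\alpha$, nonzero level) at which that arm meets $\beta$. This is clear in plain and patch zones. In a hook zone, arm $\iota$ crosses the line of $\beta$ when $(\iota j-\sigma)d=u-\mu v$. If this level is nonzero, then (1) gives $y_\sigma=\iota\omega_\sigma\operatorname{sgn}(u-\mu v)$. This equals $\delta$ for only one $\iota$, proving the claim.

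Now suppose that a segment of $\alpha$ meets a segment of $\beta$. By $(*)$, their untranslated lines cross strictly between the same two cuts, and hence in the same layer. The claim therefore determines the two segments. Their slopes differ by a unit, so they share only one point.

**(c)** Take two members of $\mathcal A$, with types $i,i'$ and parameters $v,v'$.

Suppose $i\ne i'$. The types share a layer in some plain zone. Their untranslated lines cross there at the level $d$ with $(i'-i)d=v-v'$. If $d$ is more than $2R$ from every cut, the members meet by $(*)$. Otherwise $d$ has an integer representative within $2R$ of $\ell q/t$ for some $0\le\ell<t$. In the patch zone the lines cross at level $d+10R(i+i')$. This level is at least $3R$ from the cuts, in an interval where the two types share a layer. So again the members meet.

Suppose $i=i'$. If $v=v'$, the members share a segment. Otherwise put $D=(v'-v)/(2j)\ne0$. In the hook zone with multiplier $\mu$, an untranslated arm of one member crosses the opposite arm of the other at level $\|\mu D\|$. It suffices to find $\mu$ for which this level is below $q/12$ and more than $2R$ from every cut.

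By pigeonhole, $0<\|mD\|\le q/14$ for some $1\le m\le13$. If $\mu=m$ fails, then $\|mD\|$ is within $2R$ of a cut, so $1\le\|tmD\|\le2Rt$. Then $\mu=3Rtm$ gives a level in $[3R,6R^2t]$, which works for large $q$.

### 2.3 Proof of (d)

**Lemma 3.** *Let $U$ be a union of $j\le2$ disjoint segments in a box, and let $T$ be a subset of that box. Suppose that, for $2j+1$ distinct slopes, $T$ and $U$ have equally many points on every segment of that slope. Assume that all slopes involved are integers of absolute value at most $n+2$. Then $T=U$.*

*Proof.* Clearly $|T|=|U|$, so assume $j\ge1$. Call segments with one of the $2j+1$ slopes *test segments*. The $x$-coordinates of any segment involved lie in an arc of length at most $(n+2)q/t<q/1000$. Every test segment through a point of $T\cup U$ meets $U$. So $U$ and all these test segments lie over at most two arcs, each of length less than $q/300$.

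Cut $\mathbb Z_q$ outside these arcs and regard $x$ as an integer. All these segments become parts of real lines. For each test slope $\sigma$, the integer $x-\sigma d$ then has the same multiset of values on $T$ as on $U$.

For $e\le2j$, the forms $(x-\sigma d)^e$ span the homogeneous polynomials of degree $e$, by the Vandermonde determinant. Thus every polynomial of degree at most $2j$ has the same sum over $T$ as over $U$. Apply this to the product of the squares of the equations of the $j$ lines containing $U$. This polynomial is nonnegative, and its zeros in the box are exactly $U$. Hence $T\subseteq U$. ∎

Let $T$ have size at most $|\gamma|$ and meet all members of the other family that $\gamma$ meets. By (b), $|T\cap\gamma'|\ge|\gamma\cap\gamma'|$ for every $\gamma'$ in the other family. Summing over $\gamma'$ and using (a), we find that equality always holds and that $T\subseteq X$. So
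$$\phi(S)=|T\cap S|-|\gamma\cap S|$$
vanishes on every member of the other family.

Let $S$ be a segment of a base member of that family. Compare the base member with the member in which $S$ is translated, and let the parameter vary. This gives $\phi(S+x+J)=\phi(S+x)$ for all $x\in\mathbb Z_q$. As $J$ is a unit, $\phi$ is constant on the translates of $S$.

The set $\gamma$ has fewer than $q$ points in the box of $S$. So it misses some translate, and the constant is nonnegative. The constants for the segments of a base member sum to zero, so they all vanish.

Now apply Lemma 3 in each box. A member of $\mathcal A$ has at most two segments there and is tested in five slopes. A member of $\mathcal B$ has at most one and is tested in at least three. Thus $T=\gamma$, which completes the proof of Lemma 2. ∎

## 3. Proof of Proposition A

By Lemma 2(a,b), each member of $\mathcal A$ or $\mathcal B$ is disjoint from exactly $Mz$ members of the other family. Put $K=5Mz$.

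We need a bipartite graph $H$ between $\mathcal A$ and $\mathcal B$, with bounded degrees and no isolated vertices, such that whenever there is no edge between $A\subseteq\mathcal A$ and $B\subseteq\mathcal B$,
$$K|A|\le Mq-|B|\quad\text{or}\quad K|B|\le Mq-|A|.\tag{2}$$
For each fixed even $D\ge4$, there are $D$-regular multigraphs of every large order whose nontrivial eigenvalues have absolute value at most $2\sqrt D$ (Friedman [7]). Take $D=4K^2$, and let $H$ be the bipartite double cover of such a graph on $Mq$ vertices. For $A,B$ spanning no edge, the expander mixing lemma gives $K^2|A||B|\le(Mq-|A|)(Mq-|B|)$. This implies (2).

Take disjoint copies $X_i$ of $X$ for $i\in\mathbb Z_3$, and copies $H_i$ of $H$ specified below. For each edge $(\alpha,\beta)$ of $H_i$, put in $F$ a member of *class $i$*: the union of the copy of $\alpha$ in $X_i$ and the copy of $\beta$ in $X_{i+1}$. Then $F$ is uniform of size $k=a+b=566(q-z)$, and (L1) holds with an absolute constant.

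**Verification of (L2).** Members of the same class meet, by Lemma 2(c). Members of different classes share just one $X_i$, where one uses $\mathcal A$ and the other uses $\mathcal B$. So the degrees of $G$ are positive and bounded.

Take $H_0=H_1=H$. The pairs $(\alpha,\beta)$ that would complete a triangle in $G$ if used in class $2$ form a bipartite graph of bounded degree. We obtain $H_2$ from $H$ by permuting $\mathcal B$ so as to avoid these pairs. Each element has $O(1)$ forbidden images and $O(1)$ forbidden preimages, so the permutation exists by Hall's theorem.

**Verification of (L3).** This argument uses only (2) for each $H_i$, so we may assume that $g$ has class $0$ and comes from $(\alpha_0,\beta_0)$. Let $T$ cover $F\setminus N(g)$ with $|T|\le a+b$, and put $t_i=|T\cap X_i|$.

Let $A_i$ consist of the $\alpha\in\mathcal A$ whose copy in $X_i$ misses $T$. Let $B_i$ consist of the $\beta\in\mathcal B$ whose copy in $X_{i+1}$ misses $T$. Remove from $A_1$ the members disjoint from $\beta_0$, and remove from $B_2$ those disjoint from $\alpha_0$. Then $H_i$ has no edge between $A_i$ and $B_i$. Also,
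$$Mq-|A_i|\le d_At_i+Mz,\qquad Mq-|B_i|\le d_Bt_{i+1}+Mz.\tag{3}$$
In particular,
$$t_i\ge b-|A_i|,\qquad t_{i+1}\ge a-|B_i|.\tag{4}$$

The first alternative in (2) gives $|A_i|\le q$, and the second gives $|B_i|\le q$. Since $3(b-q)>a+b$, some class, say $j-1$, satisfies the second alternative. Since $2(a-q)>a+b$, class $j+1$ must then satisfy the first. Put $u=t_{j-1}$. By (2), (3) and (4),
$$u\le|B_{j-1}|+|A_{j+1}|\le\frac{2M(u+z)}K<\max(u,1).$$
Hence $u=0$ and $B_{j-1}=A_{j+1}=\varnothing$. It follows that $t_j=a$ and $t_{j+1}=b$.

If $j\ne0$, nothing was removed from $B_{j-1}$. Then $T\cap X_j$ covers all of $\mathcal B$, which requires at least $Mq/d_B=310q>a$ points. So $j=0$, and Lemma 2(d), applied in $X_0$ and $X_1$, gives $T=g$. ∎

## 4. Proof of Proposition B

Let $F$ be $C$-locking and $k$-uniform, and put $r=k+h$. By (L3), $F$ has no cover smaller than $k$. In particular $|F|\ge k$.

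We will extend each member of $F$, in boundedly many ways, by $h$ new points called *keys*. The keys supply the missing intersections. We will also add boundedly many members made entirely of keys, which force every cover to contain at least $h$ keys.

Throughout, $h$ is large in terms of $C$, and $r$ is large in terms of $h$. Constants in $O_C(\cdot)$ do not depend on $h$, while those in $O_h(\cdot)$ may depend on both $C$ and $h$. Put
$$L=\Big\lfloor\frac h{100C^2}\Big\rfloor,\qquad\eta=\frac1{8000C^2},\qquad\varepsilon=\frac\eta{100C},\qquad\theta=h^{-20}.$$

### 4.1 Nodes and tokens

A *node over $f\in F$* is a triple $(f,\kappa,s)$ with $\kappa\in\mathbb Z_3$ and $s\in[L]$. Its *kind* is $\kappa$. We create two sorts of abstract *tokens*.

- For each pair of nodes of the same kind over adjacent members of $F$, create one token. It is a *link* of both nodes.
- For each node $u=(g,\kappa,s)$ and each $s'\in[L]$, create a *block* $B(u,s')$ of tokens. Its *owner* is $u$. Its *clients* are the nodes $(f,\kappa+1,s')$ with $f\in N(g)$.

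The size $P(\deg g,s')$ of $B(u,s')$ depends only on $\deg g$ and $s'$. These $L$ sizes are as equal as possible and sum to $h-2L\deg g$. Thus
$$0.98h/L\le P(\deg g,s')\le h/L+1\le200C^2.\tag{5}$$

A *selection* of a node consists of all its links, all the tokens it owns, and one token from each block of which it is a client. A node over $g$ has $L\deg g$ links and $L\deg g$ client blocks. So every selection has exactly $h$ tokens.

Selections of nodes over adjacent members always intersect. If the kinds agree, the nodes share a link. Otherwise one node owns a block of which the other is a client.

Distinguish one token in every block. These tokens and the links are called *primary*. A link is *incident* with its two nodes. The primary token of a block is incident with the owner and the clients. The *standard selection* of a node is the one that uses the primary token of each client block.

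For $E\subseteq F$, let $\mathcal T(E)$ be the set of tokens occurring in selections of nodes over $E$.

### 4.2 A random placement

Tokens receive labels in $[h]$. A link between nodes of kind $\kappa$ has only a *$\kappa$-label*. A token owned by a node of kind $\kappa$ has a $\kappa$-label and a $(\kappa+1)$-label. The $(\kappa+1)$-label is constant on its block.

Regard the labels of primary tokens as variables. Two variables of the same kind *conflict* if their tokens are incident with a common node. Each variable conflicts with at most $(C+1)(2C+1)L\le h/25$ others. Choose uniformly at random an assignment in which conflicting variables have different values. It has the following property.

> **(R)** Condition on the values of any set of variables. Any other variable takes a given value with probability at most $2/h$. It takes that value with probability at least $1/(2h)$, unless a conditioned variable conflicting with it has that value.

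Indeed, given all other variables, it is uniform on at least $h/2$ values, which gives the upper bound. Hence with probability at least $1/2$ no unconditioned conflicting variable takes the given value, which gives the lower bound.

Next, independently at each node of kind $\kappa$, take the $\kappa$-labels not used by its incident primary tokens. Assign them to its non-primary owned tokens by a uniformly random bijection. Every selection of a node of kind $\kappa$ now contains each $\kappa$-label exactly once.

There is a *link bin* for each kind and label. There is a *block bin* for each $\kappa$ and each pair consisting of a $\kappa$-label and a $(\kappa+1)$-label. Put $w=\lfloor r/(9h)\rfloor$, and choose integers $w_0,w_1,w_2$, as equal as possible, with
$$3(2h-1)w+w_0+w_1+w_2=r.\tag{6}$$
Let $\rho=\lceil3h^3\theta r\rceil$. Give each block bin $w+\rho$ *slots*, and give each link bin of kind $\kappa$ exactly $w_\kappa+\rho$ slots. Then
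$$h(w+\rho),\ w_\kappa+\rho\in[r/10,r/8],\tag{7}$$
and there are fewer than $hr$ slots in all. Slots inherit the labels of their bins.

Independently, place each token in a uniformly random slot of the bin given by its labels. A set of slots *meets* a selection if it contains the slot of one of its tokens. Let $\Pi(\kappa,c)$ be the set of slots with $\kappa$-label $c$. It consists of $2h$ block bins and one link bin.

### 4.3 Destroying a fixed candidate cover

Fix a kind $\kappa$ and a set $Z$ of at most $2r$ slots. Call the $\kappa'$-label $c$ *dense* if $|Z\cap\Pi(\kappa',c)|\ge\eta r$. Each kind has at most $2/\eta$ dense labels. Let $D$ be the set of dense $\kappa$-labels.

A *target* is a choice of slots $\xi_c\in\Pi(\kappa,c)\setminus Z$, for $c\in D$, such that none has a dense $(\kappa+1)$-label and no two share a label of the same kind. Write the number of targets as $\nu r^{|D|}$. If $D$ is empty, then $\nu=1$.

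**Lemma 4.** *There is $\gamma=\gamma(C)>0$ such that, for every fixed $E\subseteq F$, the probability that $Z$ meets the standard selections of all nodes of kind $\kappa$ over $E$ is at most $\exp(-\gamma\nu L|E|)$.*

*Proof.* Choose at least $|E|/C^5$ members of $E$ at mutual distance at least $5$ in $G$. Go through the nodes $(f,\kappa,s)$ over these members with $s\le L/4$, exposing the labels and slots of each standard selection in turn. These selections have no tokens in common. It suffices to show that each one misses $Z$ with conditional probability $\Omega_C(\nu)$.

Consider the current node $v=(f,\kappa,s)$. Variables exposed over other chosen members do not conflict with those of $v$. Let $v'=(f,\kappa,s')$ be an earlier node over $f$. Each primary token incident with $v'$ shares an incident node with only one primary token incident with $v$:

- the link $v'y$ does so with the link $vy$;
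- the primary token of $B(v',i)$ does so with that of $B(v,i)$;
- the primary token of $B(u,s')$ does so with that of $B(u,s)$.

Any other coincidence would give a triangle in $G$. The variables of one kind incident with $v'$ have distinct values. So each earlier node forbids a given label for at most one primary token of $v$.

*Step 1: hit a target.* Fix a target and treat its slots $\xi_c$ in turn. The bin of $\xi_c$ is of the sort used by the links of $v$, by its owned blocks, or by its client blocks. In each case $v$ is incident with at least $L$ primary tokens of that sort. Earlier nodes rule out at most $L/2$ of them, and at most $|D|\le L/4$ have already been used.

By (R) and (7), each remaining token lands on $\xi_c$ with conditional probability at least $2/(hr)$. The total over these tokens is at least $L/(2hr)=\Omega_C(1/r)$.

Different targets, or different assignments of tokens to a target, give disjoint events, because each $\kappa$-label occurs just once in the selection. Since $|D|=O_C(1)$, these events have total probability $\Omega_C(\nu)$. Condition on one of them.

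*Step 2: finish the blocks already started.* Expose the remaining $\kappa$-labels of primary tokens incident with $v$. For each owned block whose primary token was used in Step 1, expose its other tokens one at a time. There are $O_C(1)$ such tokens. Each has a non-dense $(\kappa+1)$-label, and its $\kappa$-label is uniform on at least $h/2$ values. So it lands in $Z$ with conditional probability at most $20\eta\le1/2$. All of them miss $Z$ with probability $\Omega_C(1)$.

*Step 3: the other tokens.* Expose all remaining $\kappa$-labels in the selection. They are not dense, since the dense labels were used in Step 1. Divide the remaining tokens into groups: single links, single client tokens, and whole owned blocks. Each block token has one unexposed label variable, common to its group.

Expose the groups in turn. By (R) and (7), a token with $\kappa$-label $c$ lands in $Z$ with probability at most $20|Z\cap\Pi(\kappa,c)|/r$, conditionally on the earlier groups. By (5), these bounds sum to at most $1/2$ within a group. Over all groups they sum to at most $40$. As $1-x\ge4^{-x}$ on $[0,1/2]$, all groups miss $Z$ with probability at least $4^{-40}$. ∎

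### 4.4 A good placement

For $\mathbf c=(c_0,c_1,c_2)\in[h]^3$, put
$$S(\mathbf c)=\bigcup_\kappa\Pi(\kappa,c_\kappa),\qquad S_\kappa(\mathbf c)=\Pi(\kappa,c_\kappa)\setminus\Pi(\kappa+1,c_{\kappa+1}).$$
The three sets $S_\kappa(\mathbf c)$ are unions of bins, and they partition $S(\mathbf c)$.

For given $\mathbf c$ and $\kappa$, call $U\subseteq S_\kappa(\mathbf c)$ *weak* if there are a set $V$ of slots outside $S(\mathbf c)$ and a set $W\subseteq F$ such that:

- $|V|+|W|\le3C|U|$;
- whenever the standard selection of a node of kind $\kappa$ over $F\setminus W$ has exactly one slot in $S(\mathbf c)$, and that slot is in $U$, the selection meets $V$.

The empty set is weak. For the same $\mathbf c$ and $\kappa$, a disjoint union of weak sets is weak.

The *excess* of a set of tokens is its size minus the number of slots it occupies.

**Lemma 5.** *Some placement has all the following properties.*

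**(P1)** *Let $E\subseteq F$ with $|E|\ge\theta r$, and let $Z$ be a set of at most $\min(2r,4|E|)$ slots. Suppose that for some $\kappa$ we have $|\Pi(\kappa,c)\setminus Z|\ge\varepsilon r$ for all $c$. Then $Z$ misses some standard selection over $E$.*

**(P2)** *If $|E|\le\theta r$ and $Z$ meets all standard selections over $E$, then $|Z|\ge L|E|/(2C)$.*

**(P3)** *No weak set has size in $[\theta r,4\varepsilon r]$.*

**(P4)** *Each slot holds at most $\log r$ tokens. Every $\mathcal T(\{f,f'\})$ has excess at most $2$. Every $\mathcal T(N(g))$ has excess at most $1$, and for all but $O_h(1)$ members $g$ it has excess $0$.*

*Proof.* For $m\ge\theta r$, the number of sets of $O_C(m)$ slots or members of $F$ is $\exp(O_C(m\log h))$. We use this for (P1) and (P3), together with the fact that $L/\log h\to\infty$.

(P1) Choose the slots of a target one at a time. At each step, the restrictions on labels exclude only $O_C(1)$ block bins of $\Pi(\kappa,c)$. So at least $\varepsilon r/2$ choices remain, and $\nu=\Omega_C(1)$. By Lemma 4, a fixed $(E,Z,\kappa)$ with $|E|=m$ fails with probability $\exp(-\Omega_C(Lm))$. The union bound is $o(1)$.

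(P2) Let $m=|E|\ge1$ and $\ell=\lceil Lm/C\rceil$. A token lies in the standard selections of at most $C$ nodes of kind $0$. So a violation yields $\ell$ tokens from these $Lm$ selections that occupy at most $\ell/2$ slots.

Condition on the labels. For $\ell$ fixed tokens, this has probability at most
$$2^\ell(10h\ell/r)^{\ell/2}\le\big(2h\sqrt{m/r}\big)^\ell.$$
There are at most $(eCr/m)^m(eCh)^\ell$ choices of $E$ and the tokens. Since $m/r\le h^{-20}$, the total probability for this $m$ is at most
$$(eCr/m)^m(m/r)^{\ell/4}\le(m/r)^m.$$
The sum over $1\le m\le\theta r$ is $o(1)$.

(P3) Fix $\mathbf c,\kappa,U,V,W$ with $m=|U|$ in the stated range and $|V|+|W|\le3Cm$. Put $Z=(S(\mathbf c)\setminus U)\cup V$ and $E=F\setminus W$. We have $|V|+|W|\le0.12\eta r$, so $|Z|\le2r$ and $|E|\ge r/2$.

For $c\ne c_{\kappa'}$, the set $S(\mathbf c)$ contains only two block bins of $\Pi(\kappa',c)$. Hence the only dense $\kappa'$-label is $c_{\kappa'}$. The targets are exactly the slots of $U$, so $\nu=m/r$.

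If a standard selection of kind $\kappa$ misses $Z$, then it misses $V$, and it has exactly one slot in $S(\mathbf c)$, which lies in $U$. So if $V,W$ witness that $U$ is weak, then $Z$ meets all standard selections of kind $\kappa$ over $E$. By Lemma 4 this has probability at most $\exp(-\gamma Lm/2)$. The union bound is again $o(1)$.

(P4) Given the labels, there are $O_h(r)$ independently placed tokens, each taking any given slot with probability $O_h(1/r)$. A fixed slot therefore holds more than $\log r$ tokens with probability $o(1/r)$. A fixed set of $O_h(1)$ tokens has excess at least $j$ with probability $O_h(r^{-j})$. Union bounds give all the assertions but the last with probability $1-o(1)$. Markov's inequality gives the last with probability at least $1/2$. ∎

### 4.5 Keys and the final family

Fix a placement as in Lemma 5. For each $(\mathbf c,\kappa)$, choose a largest weak set $U_0(\mathbf c,\kappa)$ among those of size at most $4\varepsilon r$. By (P3), it has size less than $\theta r$. Together these sets contain at most $\rho$ slots. In each bin, *mark* exactly $\rho$ slots, including all those that belong to one of these sets.

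One at a time, merge each marked slot with a different unmarked slot of the same bin. To choose the partner, use the graph consisting of $G$ and the edges from each $f\in F$ to the current slots of $\mathcal T(\{f\})$. Its maximum degree is always $O_h(\log r)$, and each bin always has $\Omega_h(r)$ unused unmarked slots. So we can choose a partner at distance greater than $4$.

Such a merge does not change the excess of any $\mathcal T(N(g))$. It may increase the excess of $\mathcal T(\{f,f'\})$ by one. This happens at most once for each pair, because afterwards $f$ and $f'$ are at distance at most $2$.

Call the resulting objects *keys*, and regard them as new points. Each key consists of one unmarked slot and at most one marked slot. A block bin has $w$ keys, and a link bin of kind $\kappa$ has $w_\kappa$ keys. From now on excess is measured in keys. Each $\mathcal T(\{f,f'\})$ has excess at most $3$, so it contains at most six pairs of tokens with equal keys. Consequently,
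$$\mathcal T(E)\text{ has excess at most }6|E|^2.\tag{8}$$

Let $\mathcal H$ consist of:

- the *ordinary members*, each the union of some $f\in F$ with the keys of a selection of a node over $f$;
- the $h^3$ *special members* $K(\mathbf c)$, where $K(\mathbf c)$ is the set of keys formed from $S(\mathbf c)$.

The tokens of a selection of kind $\kappa$ have distinct $\kappa$-labels, so ordinary members have size $k+h=r$. Special members have size $r$ by (6).

The family $\mathcal H$ is intersecting. Two ordinary members either meet in their parts from $F$ or have intersecting selections. An ordinary member of kind $\kappa$ has every $\kappa$-label, so it meets every special member. Finally, $K(\mathbf c)$ and $K(\mathbf c')$ share the block bin with $0$-label $c_0$ and $1$-label $c'_1$.

### 4.6 Counting the covers

Let $T$ be a cover of $\mathcal H$ with $|T|\le r$. Let $Z$ be its set of keys, and put
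$$Y=T\setminus Z,\qquad E=\{f\in F:f\cap Y=\varnothing\}.$$
Then $Z$ meets every selection over $E$. Let $\widehat Z$ be the set of slots forming the keys in $Z$, so that $|\widehat Z|\le2|Z|$.

Since $Z$ meets every special member, there is a kind for which all $h$ labels occur in $Z$. Adding to $Y$ one point from each member of $E$ gives a cover of $F$, so $|Y|+|E|\ge k$. Therefore
$$h\le|Z|\le h+|E|,\qquad|Y|\le k.\tag{9}$$

**Case 1: for every $\kappa$ there is $c_\kappa$ with $|\Pi(\kappa,c_\kappa)\setminus\widehat Z|<\varepsilon r$.**

We show that $T=K(\mathbf c)$. Otherwise $m=|K(\mathbf c)\setminus Z|$ satisfies $0<m<3\varepsilon r$, and
$$|Z\setminus K(\mathbf c)|+|Y|\le m.$$
For some $\kappa$, at least $m/3$ of the missing keys come from $S_\kappa(\mathbf c)$. Let $U$ be the set of their unmarked slots. Put $V=\widehat Z\setminus S(\mathbf c)$ and $W=F\setminus E$. By (L1),
$$|V|+|W|\le2|Z\setminus K(\mathbf c)|+C|Y|\le Cm\le3C|U|.$$
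Every standard selection over $E$ meets $\widehat Z$. If its only slot in $S(\mathbf c)$ lies in $U$, it must therefore meet $V$. So $U$ is weak.

The set $U$ is nonempty and disjoint from the marked set $U_0(\mathbf c,\kappa)$. Their union is a larger weak set of size at most $3\varepsilon r+\theta r\le4\varepsilon r$. This contradicts the choice of $U_0(\mathbf c,\kappa)$. Thus Case 1 gives at most $h^3$ covers.

**Case 2: Case 1 does not hold.**

If $|E|\ge\theta r$, then (9) gives $|\widehat Z|\le\min(2r,4|E|)$, contradicting (P1). So (P2) applies, and $L|E|/(2C)\le2(h+|E|)$. Hence
$$|E|\le8Ch/L=O_C(1).\tag{10}$$

Fix a kind $\kappa$ for which all labels occur in $Z$. Call a token *chosen* if its key is in $Z$, and call a block *full* if all its tokens are chosen. By (8), (9) and (10), $\mathcal T(E)$ has at most $h+O_C(1)$ chosen tokens, and only $O_C(1)$ of them lack a $\kappa$-label.

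Every node over $E$ has a chosen link, a chosen owned token, or a full client block. Otherwise one of its selections would miss $Z$.

*Claim 1. There is $g\in F$ with $Y=g$, $E=N(g)$ and $|Z|=h$.*

The links and owned tokens of nodes of kind $\kappa+1$ have no $\kappa$-label. Each is a link or owned token of at most two nodes. So for all but $O_C(1)$ values of $s\in[L]$, every node $(f,\kappa+1,s)$ with $f\in E$ is a client of a full block.

Suppose that each such $s$ required at least two blocks. By (5), $\mathcal T(E)$ would then contain at least
$$2(L-O_C(1))\cdot0.98h/L>1.5h$$
chosen tokens, which is too many. So for some $s$, at most one block is needed to serve all of $E$. This means that $E\subseteq N(g)$ for some $g\in F$.

Now $Y$ covers $F\setminus N(g)$ and $|Y|\le k$. By (L3), $Y=g$. Hence $E=N(g)$ and $|Z|=h$, proving Claim 1. In particular, $Z$ consists of exactly one key with each $\kappa$-label.

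*Claim 2. The set $\mathcal T(N(g))$ contains at least $h$ chosen tokens.*

All chosen tokens now have a $\kappa$-label. So for every $s$, the nodes $(f,\kappa+1,s)$ with $f\in N(g)$ are all clients of full blocks. These blocks contain at least $P(\deg g,s)$ tokens. If there are two or more blocks, this follows from (5). If there is just one, owned by a node over $g'$, then $N(g)\subseteq N(g')$. In that case (L3) gives $g=g'$ as sets, so $\deg g'=\deg g$. Summing over $s$ gives at least $h-2L\deg g$ chosen tokens.

Next consider the $2L\deg g$ nodes of kinds $\kappa$ and $\kappa-1$ over $N(g)$. None has a full client block. For kind $\kappa$, such a block has several distinct keys with the same $\kappa$-label. For kind $\kappa-1$, its keys have no $\kappa$-label. So each of these nodes has a chosen link or a chosen owned token.

Since $G$ is triangle-free, $N(g)$ is independent, and so these tokens are distinct. They also differ from the tokens already counted, whose owners lie over neighbours of members of $N(g)$ and hence not over $N(g)$. This proves Claim 2.

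We can now count the covers in Case 2. If $\mathcal T(N(g))$ has excess $0$, Claim 2 shows that all keys of $Z$ are keys of $\mathcal T(N(g))$. This leaves $O_h(1)$ choices of $Z$ for each of the at most $Ck$ members $g$.

By (P4), there are only $O_h(1)$ other members $g$, and for these the excess is $1$. At least $h-1$ keys of $Z$ are then keys of $\mathcal T(N(g))$, and the last key has fewer than $hr$ possible values. So these members contribute $O_h(r)$ covers in total.

Altogether $\mathcal H$ has $O_h(r)$ covers of size at most $r$. This proves Proposition B, and with it Theorem 1. ∎
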